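\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\tv}{\widetilde v}
\newcommand{\tu}{\widetilde u}
\newcommand{\tr}{\widetilde\rho}
\newcommand{\hu}{\widehat u}
\newcommand{\hh}{\widehat h}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}

\title[Outflow problem with large data]{Global asymptotic behavior toward viscous shocks of arbitrary strength for the outflow problem of barotropic Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the barotropic Navier--Stokes equations with constant viscosity on a half-line, when the gas leaves through the boundary more slowly than it arrives from infinity. We determine the large-time behavior of every $H^1$ solution without vacuum. There is no restriction on the size of the data, the strength of the wave, or its initial distance from the boundary. Let $s$ be the speed of the shock determined by the boundary velocity and the far-field state. If $s>0$, the solution converges uniformly to the outgoing viscous shock, up to a shift. If $s=0$, it converges to the standing shock, which recedes to infinity with vanishing speed. If $s<0$, it converges to the boundary layer. We also prove a stability estimate that is uniform in the viscosity and yields the inviscid limit in all three cases. The proof extends the variational contraction of Mei and Yuan to the outflow boundary, which is a free boundary in mass coordinates.
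\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
The motion of a viscous barotropic gas in $\R_+=(0,\infty)$ is governed by
\begin{equation}\label{NS}
\begin{aligned}
&\rho_t+(\rho u)_x=0,\qquad t>0,\quad x>0,\\
&(\rho u)_t+(\rho u^2+\rho^\gamma)_x=\mu u_{xx},
\end{aligned}
\end{equation}
where $\gamma>1$ and $\mu>0$ are constants. We impose
\begin{equation}\label{BC}
u(t,0)=u_b,\qquad (\rho,u)\to(\rho_+,u_+)\ \text{ as }x\to\infty,\qquad (\rho,u)|_{t=0}=(\rho_0,u_0),
\end{equation}
with $\rho_+>0$. The cases $u_b>0$, $u_b=0$ and $u_b<0$ lead to the inflow, impermeable wall and outflow problems. In the first two cases the mass flux through the boundary is known in advance. In the outflow problem it is not, because the density cannot be prescribed at $x=0$. This paper treats the whole compressive regime of the outflow problem,
\begin{equation}\label{comp}
u_+<u_b<0.
\end{equation}
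By scaling we take $\mu=1$, except in Theorem \ref{thm:inviscid}.

Write $v=1/\rho$, $v_+=1/\rho_+$ and $p(v)=v^{-\gamma}$. The Rankine--Hugoniot conditions determine a unique 2-shock with right state $(v_+,u_+)$ and left velocity $u_b$. Its left volume $v_-<v_+$, its mass flux $\sigma_0$ and its speed $s$ are given by
\begin{equation}\label{RH}
(u_b-u_+)^2=(p(v_-)-p(v_+))(v_+-v_-),\qquad \sigma_0=\frac{u_b-u_+}{v_+-v_-},\qquad s=u_++\sigma_0v_+ .
\end{equation}
To describe all the expected asymptotic states at once, set
\begin{equation}\label{sigma}
\sigma:=\max\Big\{\sigma_0,-\frac{u_+}{v_+}\Big\},\qquad v_b:=v_+-\frac{u_b-u_+}{\sigma},\qquad s_+:=u_++\sigma v_+=\max\{s,0\},
\end{equation}
and, for $a>0$,
\begin{equation}\label{hats}
\hu(a):=u_++\sigma(v_+-a),\qquad \hh(a):=u_++\frac{p(a)-p(v_+)}{\sigma},\qquad f(a):=\hu(a)-\hh(a).
\end{equation}
Then $(\tr,\tu)(x-s_+t)$ solves \eqref{NS} whenever
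\begin{equation}\label{profile}
\tv'=f(\tv),\qquad \tr=1/\tv,\qquad \tu=\hu(\tv).
\end{equation}

\noindent$\bullet$ (Viscous shock, $s\ge0$): Here $v_b=v_-$. The solution of \eqref{profile} with $\tv(0)=(v_-+v_+)/2$ connects $(v_-,u_b)$ at $-\infty$ to $(v_+,u_+)$ at $+\infty$. It is outgoing if $s>0$ and standing if $s=0$. No translate of it satisfies the boundary condition.

\smallskip
\noindent$\bullet$ (Boundary layer, $s<0$): Here $v_b=v_+u_b/u_+$. The solution of \eqref{profile} on $\R_+$ with $\tv(0)=v_b$ is a stationary solution of \eqref{NS} satisfying the boundary and far-field conditions.

\smallskip
The speed $s$ increases with $u_b$. If the far-field state is subsonic or sonic, then $s>0$ throughout \eqref{comp}. If it is supersonic, all three signs occur.

\subsection{Literature review}
Matsumura \cite{M01} classified the expected asymptotic states of the half-line problems. The stability of outgoing shocks was proved by the anti-derivative method in \cite{MM99} for the impermeable wall and in \cite{HMS03} for the inflow problem; see \cite{Chang} for large shocks at the wall. Huang, Kang, Kim and Lee \cite{HKKL} brought the method of $a$-contraction with shifts \cite{KV21} to these two problems. They treated small $H^1$ perturbations of a weak shock located far from the boundary.

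For the outflow problem, boundary layers and their superpositions with rarefaction waves were studied in \cite{KNZ03,KZ08}, and large perturbations of such waves in \cite{HQ09}. Layers of large amplitude were studied by Evans function methods in \cite{CHNZ,NZ09}. The first result on shocks is due to Kang, Oh and Wang \cite{KOW}. As in \cite{HKKL}, the shock is weak, the perturbation is small, and the shock starts far from the boundary. The interaction of a standing shock with a boundary was analyzed by Liu and Yu \cite{LY97} for the Burgers equation.

On the whole line, shocks of arbitrary strength are stable under small perturbations of zero mass \cite{VY16,HH20}. For constant viscosity, Zhang and Zhao \cite{ZZ} recently allowed large $H^1$ perturbations of a shock that is weak relative to the data. Wu and Yuan \cite{WY} allowed any shock and perturbations of small energy. For viscosities $v^{-\alpha}$ with $0<\alpha\le\gamma$, Mei and Yuan \cite{MY} removed both restrictions by a variational contraction principle. They also extended the inviscid stability theorem of Kang and Vasseur \cite{KV-Inv} to large shocks. Their work is the closest to ours in method.

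\subsection{Main results}
We assume only that
\begin{equation}\label{data}
(\rho_0-\rho_+,u_0-u_+)\in H^1(\R_+),\qquad \inf_{\R_+}\rho_0>0,\qquad u_0(0)=u_b .
\end{equation}
A \emph{strong solution} on $[0,T]$ is a solution with $(\rho-\rho_+,u-u_+)\in C([0,T];H^1(\R_+))$, $u_{xx}\in L^2(0,T;L^2(\R_+))$ and $\inf\rho>0$.

\begin{theorem}[Large-time behavior]\label{thm:main}
Let $\gamma>1$ and $\rho_+>0$, and assume \eqref{comp}. For any data satisfying \eqref{data}, the problem \eqref{NS}--\eqref{BC} has a unique global strong solution. There is a constant $C$, depending on the data, such that
\begin{equation}\label{bounds}
C^{-1}\le\rho\le C,\qquad |u|\le C,\qquad \|(\rho_x,u_x)(t)\|_{L^2(\R_+)}\le C\qquad\text{for all }t\ge0.
\end{equation}
Moreover, the following hold.
\begin{enumerate}
\item[(i)] If $s>0$, there is a shift $X\in C^1([0,\infty))$ such that
\begin{equation}\label{conv}
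\lim_{t\to\infty}\sup_{x\in\R_+}\big|(\rho,u)(t,x)-(\tr,\tu)(x-st-X(t))\big|=0,\qquad \lim_{t\to\infty}\dot X(t)=0.
\end{equation}
\item[(ii)] If $s=0$, then \eqref{conv} holds with a $C^1$ shift that satisfies $\lim_{t\to\infty}X(t)=+\infty$.
\item[(iii)] If $s<0$, then $\lim_{t\to\infty}\sup_{x\in\R_+}|(\rho,u)(t,x)-(\tr,\tu)(x)|=0$.
\end{enumerate}
\end{theorem}

Our second result is uniform in the viscosity. Let $(\bar v,\bar u)(t,x)$ equal $(v_-,u_b)$ for $0<x<st$ and $(v_+,u_+)$ for $x>st$. If $s\le0$, this is the constant state $(v_+,u_+)$. Put
\[
Q(v)=\frac{v^{1-\gamma}}{\gamma-1},\qquad Q(v|a)=Q(v)-Q(a)+p(a)(v-a),
\]
and, for the solution with viscosity $\mu$,
\[
\cE_\mu(t):=\int_{\R_+}\rho\Big(\frac12\Big|u+\mu\frac{\rho_x}{\rho^2}-\bar u\Big|^2+Q(v|\bar v)\Big)dx .
\]

\begin{theorem}[Inviscid limit]\label{thm:inviscid}
Assume \eqref{comp}. There is a constant $C$, depending only on $\gamma,\rho_+,u_+,u_b$, such that for all $\mu>0$, all data satisfying \eqref{data} and all $t\ge0$,
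\begin{equation}\label{unif}
\cE_\mu(t)\le C\big(\cE_\mu(0)+\mu\big)+C\sqrt{t\,\big(\cE_\mu(0)+\mu\big)} .
\end{equation}
If $s<0$, the last term can be omitted. In particular, if $\cE_\mu(0)\to0$ as $\mu\to0$, then $\cE_\mu(t)\to0$ locally uniformly in $t$.
\end{theorem}

\begin{remark}
Part (i) of Theorem \ref{thm:main} removes all three restrictions of \cite{KOW}. The initial data need not resemble a shock at all; the density may be constant, for example. In part (ii) there is no stationary solution. The boundary repels the shock, whatever the initial data. Part (iii) shows that $s=0$ is the exact threshold for a shock to leave the boundary. In every case $v(t,0)\to v_b$, which identifies the limiting outflow rate.
\end{remark}

\begin{remark}
We do not treat the expansive regime $u_b<u_+$, where the interior dissipation in Lemma \ref{lem:interior} loses its sign. We also give no rate for $X(t)$ in part (ii).
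\end{remark}

\subsection{Main ideas for the proof}
In the method of $a$-contraction one compares the solution with a translate of the profile. Mei and Yuan \cite{MY} compare it instead with a monotone deformation of the profile. They weight the relative entropy by the reciprocal of the reference pressure, add an entropic penalty for the deformation, and minimize. The two integrals in our functional \eqref{J} are the constant-viscosity version of theirs, and Lemma \ref{lem:interior} is the counterpart of their dissipation identity. We give complete proofs and use none of their results.

Two further difficulties have to be overcome.

First, in mass coordinates the boundary moves with the unknown speed $|u_b|\rho(t,0)$, and the profile violates the boundary condition. In \cite{HKKL,KOW} the resulting terms are small because the shock stays far away. For arbitrary data they are large. We add to the functional a \emph{boundary cost}, chosen so that the natural boundary condition of the minimizer is the physical condition $u=u_b$. The boundary pressure then drops out of the interior estimate. What remains, including the effect of the moving boundary, has a good sign because $\kappa e^{1-\kappa}\le1$. This boundary dissipation is what expels the standing shock.

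Second, the functional controls neither the velocity nor the pointwise size of the density, and its minimizer need not depend continuously on time. We obtain uniform bounds from a truncated $v\ln v$ entropy and an energy estimate on unit time intervals. The shift is constructed only at the end.

\subsection{Organization of the paper}
Section \ref{sec:2} collects preliminaries. Section \ref{sec:3} defines the functional, states the a priori estimates and deduces global existence. The estimates are proved in Sections \ref{sec:4} and \ref{sec:5}. Section \ref{sec:6} completes the proof of Theorem \ref{thm:main}, and Section \ref{sec:7} proves Theorem \ref{thm:inviscid}.

\section{Preliminaries}\label{sec:2}
We write $\|\cdot\|$ for the norm of $L^2(\R_+)$. Integrals without limits are taken over the spatial domain.

\subsection{Estimates on the relative quantities}
\begin{lemma}\label{lem:rel}
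Let $0<v_*<v_+$ and $K:=[v_*/2,2v_+]$. There is $C$ such that, for $a,a'\in[v_*,v_+]$ and $v>0$:
\begin{enumerate}
\item $|v-a|+|\ln(v/a)|\le C\big(Q(v|a)+Q(v|a)^{1/2}\big)$, and $1+v\le CQ(v|a)$ if $v\notin K$;
\item $|a-a'|^2\le C\big(Q(v|a)+Q(v|a')\big)$ and $Q(v|a)\le C\big(Q(v|a')+|a-a'|^2\big)$;
\item with $\theta=a/v$,
\[
\frac{Q(v)-Q(a)}{p(a)}\ge a\ln\theta,\qquad \frac{Q(v|a)}{p(a)}\ge v(\theta\ln\theta-\theta+1).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
The quantity $Q(v|a)$ is comparable to $|v-a|^2$ for $v\in K$, and to $v+v^{1-\gamma}$ for $v\notin K$. This gives (1) and (2). For (3), note that $(Q(v)-Q(a))/p(a)=a(\theta^{\gamma-1}-1)/(\gamma-1)\ge a\ln\theta$, and add $v-a$.
\end{proof}

For $q,r\ge0$ we use the nonnegative function
\begin{equation}\label{L}
L(q,r):=q\ln\frac qr-q+r=\sup_{\xi\in\R}\big\{\xi q-(e^\xi-1)r\big\}.
\end{equation}
The supremum defines $L$ when $q$ or $r$ vanishes.

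\subsection{Viscous shock wave and boundary layer}
Define
\[
g(a):=u_b-\hh(a).
\]
This function is strictly increasing and has a unique zero $v_*\in(0,v_+)$, which is simple. From now on, Lemma \ref{lem:rel} is used with this $v_*$. Since $\hu(v_b)=u_b$,
\begin{equation}\label{gf}
g(a)-f(a)=u_b-\hu(a)=\sigma(a-v_b),\qquad |u_b|=\sigma v_b-s_+ .
\end{equation}

\begin{lemma}\label{lem:f}
The function $f$ is strictly concave and positive on $(v_*,v_+)$, and $v_+$ is a simple zero. If $s\ge0$, then $v_*=v_b=v_-$ is also a simple zero. If $s<0$, then $v_*<v_b<v_+$ and $f(v_*)>0$.
\end{lemma}
\begin{proof}
Strict concavity and $f(v_+)=0$ are clear. Moreover,
\[
g(v_b)=f(v_b)=\frac{v_+-v_b}{\sigma}\Big(\sigma^2-\frac{p(v_b)-p(v_+)}{v_+-v_b}\Big).
\]
If $s\ge0$, this vanishes by \eqref{RH}. If $s<0$, then $\sigma>\sigma_0$ and $v_-<v_b<v_+$, so it is positive by the convexity of $p$. In that case $v_*<v_b$ and $f(v_*)=\sigma(v_b-v_*)>0$. The remaining claims follow from concavity.
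\end{proof}
In particular, the profiles described after \eqref{profile} exist and satisfy $\tv'>0$.

\subsection{Mass coordinates and effective velocity}
For a strong solution, set
\[
z=\int_0^x\rho(t,x')\,dx',\qquad Y(t)=|u_b|\int_0^t\rho(t',0)\,dt',\qquad y=z+Y(t).
\]
Then $y$ is the Lagrangian mass coordinate, and the gas occupies $\{y>Y(t)\}$. In the variables $(t,y)$,
\begin{equation}\label{Lag}
v_t=u_y,\qquad u_t+p(v)_y=\Big(\frac{u_y}{v}\Big)_y,\qquad u|_{y=Y(t)}=u_b,\qquad \dot Y=\frac{|u_b|}{v|_{y=Y(t)}}>0 .
\end{equation}
As in \cite{VY16,KV21,HKKL}, we use the effective velocity
\begin{equation}\label{h}
h:=u-w,\qquad w:=(\ln v)_y=-\frac{\rho_x}{\rho^2},\qquad\text{which satisfies}\qquad h_t=-p(v)_y .
\end{equation}
At a fixed time we regard all quantities as functions of $z\in\R_+$. In this variable $(v-v_+,u-u_+)\in C([0,T];H^1)$ and $h-u_+\in C([0,T];L^2)$. Along the profile \eqref{profile} we have $h=\hh(v)$ and $w=f(v)$.

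\section{A priori estimates and global existence}\label{sec:3}

\subsection{Local existence of solutions}
We use the standard local theory; see \cite{KNZ03,KOW}. It follows from the usual iteration. The continuity equation needs no boundary condition, since its characteristics leave the domain.

\begin{proposition}\label{prop:local}
Let $u_b<0$. For data satisfying \eqref{data}, the problem \eqref{NS}--\eqref{BC} has a unique strong solution on an interval $[0,T_0]$. The time $T_0>0$ depends on the data only through upper bounds for $\|(\rho_0-\rho_+,u_0-u_+)\|_{H^1}$ and $\|1/\rho_0\|_{L^\infty}$.
\end{proposition}

\subsection{Construction of the reference profile}
Let $U=(v,h)$ satisfy
\begin{equation}\label{state}
v-v_+\in H^1(\R_+),\qquad \inf v>0,\qquad h-u_+\in L^2(\R_+).
\end{equation}
A \emph{reference} is a nondecreasing, locally absolutely continuous function $V:[0,\infty)\to[v_*,v_+]$. For a reference $V$ we write
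\[
q:=\frac{V_z}{V},\qquad H:=h-\hh(V),\qquad \pi:=\frac{p(v)}{p(V)},\qquad W=W(U,V):=\frac{\frac12H^2+Q(v|V)}{p(V)} .
\]
The boundary cost is
\begin{equation}\label{B}
B(a):=\frac1\sigma\int_{v_b}^a\ln\frac{g(r)}{f(r)}\,\frac{dr}{r},\qquad v_*\le a\le v_+ .
\end{equation}
It is continuous by Lemma \ref{lem:f}, and nonnegative by \eqref{gf}. We define
\begin{equation}\label{J}
\cJ(U,V):=\int W\,dz+\frac1\sigma\int L(q,f(V))\,dz+B(V(0)),\qquad J(U):=\inf_V\cJ(U,V).
\end{equation}
Differentiating $W$ in its second argument gives
\begin{equation}\label{N}
V\partial_VW=\gamma N,\qquad N:=W+\frac H\sigma-(v-V)=\frac{H^2}{2p(V)}+\frac H\sigma+\frac{Q(v)-Q(V)}{p(V)} .
\end{equation}

\begin{proposition}\label{prop:min}
Under \eqref{state}, the infimum $J=J(U)$ is finite and attained. Every minimizer satisfies $v_*<V<v_+$ and $v_+-V\in L^1$. Its logarithmic derivative $q$ is positive and locally absolutely continuous on $[0,\infty)$, and
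\begin{equation}\label{EL}
q(0)=g(V(0)),\qquad (q-f(V))_z=\gamma\sigma qN\in L^1,\qquad \lim_{z\to\infty}(q-f(V))=0 .
\end{equation}
Moreover, with $C$ depending only on $\gamma,\rho_+,u_+,u_b$,
\begin{equation}\label{qb}
\int q\,dz\le C,\qquad \int\big(W+f(V)\big)\,dz\le C(1+J),\qquad \|q\|_{L^\infty}\le Ce^{CJ}.
\end{equation}
\end{proposition}

The first condition in \eqref{EL} reads $\hh(V)+(\ln V)_z=u_b$ at $z=0$. It is the boundary condition $h+(\ln v)_z=u_b$ imposed on the reference, and it is the reason for the choice \eqref{B}.

\subsection{A priori estimates}
Let $(\rho,u)$ be a strong solution on $[0,T]$, and write $J(t)=J(U(t))$. For a minimizer $V$ at time $t$, put
\[
\kappa:=\frac{v_b}{V(0)},\qquad \theta:=\frac{V(0)}{v|_{z=0}},
\]
and define the interior and boundary dissipations
\begin{equation}\label{D}
D_I:=\int\Big(\frac{\pi_z^2}{\gamma\pi}+\frac{\gamma\sigma q\pi H^2}{2p(V)}\Big)dz,\qquad
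D_B:=\sigma V(0)\big(1-\kappa e^{1-\kappa}\big)+|u_b|\,L\big(\theta,e^{1-\kappa}\big).
\end{equation}
Both are nonnegative.

\begin{proposition}\label{prop:entropy}
The function $J$ is continuous and nonincreasing on $[0,T]$. Set $\cD:=-J'$. For almost every $t$ and every minimizer at time $t$,
\begin{equation}\label{diss}
D_I+D_B\le\cD(t),\qquad\text{and}\qquad\int_0^T\cD\,dt\le J(0).
\end{equation}
\end{proposition}

\begin{proposition}\label{prop:H1}
There is $C$, depending on the data but not on $T$, such that \eqref{bounds} holds on $[0,T]$ and
\begin{equation}\label{extra}
\|u-\hu(v)\|\le C,\qquad \int_t^{\min\{t+1,T\}}\big\|(\rho_t,u_t)\big\|^2dt'\le C\qquad(0\le t\le T).
\end{equation}
In the second estimate the time derivatives are taken at fixed $x$.
\end{proposition}

\subsection{Global existence}
By \eqref{extra}, $\|(\rho,u)(t)-(\rho_0,u_0)\|\le C(1+t)$. Together with \eqref{bounds}, this allows us to iterate Proposition \ref{prop:local} for all time. The same estimates and the inequality $\|\phi\|_{L^\infty}^2\le2\|\phi\|\|\phi_x\|$ show that
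\begin{equation}\label{UC}
(\rho,u)\ \text{ is bounded and uniformly continuous on }[0,\infty)\times[0,\infty).
\end{equation}

\section{Relative entropy estimates}\label{sec:4}

\subsection{Proof of Proposition \ref{prop:min}}
\noindent$\bullet$ (Existence): The reference $V\equiv v_+$ has finite cost. Every reference satisfies $\int q\le\ln(v_+/v_*)$. Taking $\xi=-1$ in \eqref{L} gives $(1-e^{-1})f(V)\le L(q,f(V))+q$. This proves the first two bounds in \eqref{qb} for any minimizer.

If $\cJ(U,V)<\infty$, then $\hh(V)-u_+\in L^2$, so $V\to v_+$ as $z\to\infty$. Since $f(V)\in L^1$ and $v_+$ is a simple zero of $f$, we get $v_+-V\in L^1$.

Let $V_n$ be a minimizing sequence. Taking $\xi$ large in \eqref{L} shows that $q_n$ is uniformly integrable. Along a subsequence, $V_n$ therefore converges locally uniformly to a reference $V$, and $q_n\rightharpoonup q$ in $L^1_{\rm loc}$. By \eqref{L}, the integral $\int L(q,f(V))$ is the supremum of $\int\big(\xi q-(e^\xi-1)f(V)\big)$ over bounded, compactly supported functions $\xi(z)$. Hence it is lower semicontinuous. Fatou's lemma and the continuity of $B$ then show that $V$ is a minimizer.

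\smallskip
\noindent$\bullet$ (The constraint is inactive): For references with $V(\infty)=v_+$ we have
\[
\int q\ln f(V)\,dz=\int_{V(0)}^{v_+}\ln f(r)\,\frac{dr}r,
\]
and both integrals converge absolutely. Thus, up to an additive constant,
\begin{equation}\label{split}
\begin{gathered}
\sigma\cJ(U,V)=\int(q\ln q-q)\,dz+\mathcal K(V),\\
\mathcal K(V):=\int\big(\sigma W+f(V)\big)dz+\int_{v_b}^{V(0)}\ln g(r)\,\frac{dr}r .
\end{gathered}
\end{equation}
Suppose that a minimizer has $V(0)=v_*$, and consider $V_\e=v_+^\e V^{1-\e}$. Then $q_\e=(1-\e)q$ and $0\le V_\e-V\le C\e(v_+-V)$. Since $|\partial_VW|\le C(1+|h-u_+|^2)$ and $v_+-V\in L^1\cap L^\infty$, the integrals in $z$ in \eqref{split} change by $O(\e)$. The last integral decreases by at least $c\e|\ln\e|$, because $v_*$ is a simple zero of $g$. This contradicts minimality. Hence $V(0)>v_*$.

\smallskip
\noindent$\bullet$ (Euler--Lagrange equation): Let
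\[
\Xi(z):=\ln g(V(0))+\int_0^z\big(\gamma\sigma N+Vf'(V)\big)dz'.
\]
Fix $n>0$. Put $q_\e=q+\e(e^\Xi-q)\mathbf 1_{(0,n)}$ and $V_\e(z)=v_+\exp(-\int_z^\infty q_\e)$. For small $\e>0$ this is a reference, and $\e^{-1}\ln(V_\e/V)$ is a fixed bounded function supported in $[0,n]$. By \eqref{N} and Fubini's theorem,
\[
\frac{d}{d\e}\mathcal K(V_\e)\Big|_{\e=0}=-\int_0^n\Xi\,(e^\Xi-q)\,dz .
\]
Minimality and the convexity of $q\ln q-q$ now give
\[
0\le\int_0^n\Big[(\Xi e^\Xi-e^\Xi)-(q\ln q-q)-\Xi(e^\Xi-q)\Big]dz=-\int_0^nL(q,e^\Xi)\,dz .
\]
Therefore $q=e^\Xi>0$, and in particular $V<v_+$. Since $f(V)_z=qVf'(V)$, this yields the two equations in \eqref{EL}.

By Lemma \ref{lem:rel}(1), $|N|\le C(W+W^{1/2})$. So on any unit interval $I$, the oscillation of $\ln q$ is at most $C(1+J)$, and $\sup_Iq\le Ce^{CJ}\int_Iq$. This proves the last bound in \eqref{qb} and shows that $q\to0$ at infinity. Finally, $qN\in L^1$ because $q\in L^2\cap L^\infty$ and $N\in L^1+L^2$. \qed

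\subsection{Estimate on the interior terms}
Fix a time $t$ and a minimizer $V$ at that time. By the definitions of $h$, $\pi$ and $f$,
\begin{equation}\label{uid}
w=q-\frac{\pi_z}{\gamma\pi},\qquad u-\hu(V)=H+w-f(V).
\end{equation}
If $V$ is frozen in the coordinate $y$, then \eqref{Lag} and \eqref{h} give
\[
\partial_tW=(1-\pi)u_z-H\frac{p(v)_z}{p(V)}.
\]
Set
\[
\Delta:=u_b-\hu(V(0))=\sigma(V(0)-v_b)=(q-f(V))|_{z=0},
\]
where we used \eqref{gf} and \eqref{EL}.

\begin{lemma}\label{lem:interior}
We have
\[
I:=\int\Big((1-\pi)u_z-H\frac{p(v)_z}{p(V)}\Big)dz\le-\Delta-D_I .
\]
\end{lemma}
\begin{proof}
By Proposition \ref{prop:min}, both $\pi-1$ and $u-\hu(V)$ belong to $H^1$. Also,
\[
\frac{p(v)_z}{p(V)}=\pi_z-\gamma q\pi,\qquad \hu(V)_z=-\sigma qV .
\]
Write $u=(u-\hu(V))+\hu(V)$, integrate by parts in the first piece, and use \eqref{uid}. The terms $\pm H\pi_z$ cancel, and we obtain
\[
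I=(\pi(0)-1)\Delta+\int\Big(-\frac{\pi_z^2}{\gamma\pi}+\gamma q\pi H+\pi_z\big(q-f(V)\big)+\sigma qV(\pi-1)\Big)dz .
\]
By \eqref{EL},
\[
\int\pi_z\big(q-f(V)\big)dz=-\pi(0)\Delta-\gamma\sigma\int q\pi N\,dz .
\]
The boundary pressure therefore drops out:
\[
I=-\Delta+\int\Big(-\frac{\pi_z^2}{\gamma\pi}+\gamma q\pi(H-\sigma N)+\sigma qV(\pi-1)\Big)dz .
\]
From \eqref{N} and Lemma \ref{lem:rel}(3),
\[
H-\sigma N\le-\frac{\sigma H^2}{2p(V)}-\frac{\sigma V}{\gamma}\ln\pi .
\]
Hence $I\le-\Delta-D_I-\sigma\int qV(\pi\ln\pi-\pi+1)\,dz$, and the last integral is nonnegative.
\end{proof}

\subsection{Estimate on the boundary terms}
The motion of the boundary removes part of the integrals in \eqref{J} and changes the boundary cost. Its contribution will be bounded by
\[
\mathcal P:=\dot Y\Big[-\frac{Q(v|V)}{p(V)}-\frac1\sigma L(q,f(V))+B'(V)V_z\Big]_{z=0}.
\]

\begin{lemma}\label{lem:boundary}
We have $\mathcal P-\Delta\le-D_B$.
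\end{lemma}
\begin{proof}
At $z=0$ we have $q=g(V)$, so $\sigma B'(V)V_z=q\ln(q/f(V))$. The last two terms in the bracket thus add up to $\Delta/\sigma=V(0)(1-\kappa)$. Since $\dot Y=|u_b|/v|_{z=0}$, Lemma \ref{lem:rel}(3) gives
\[
\mathcal P\le|u_b|\big[(1-\kappa)\theta-(\theta\ln\theta-\theta+1)\big]
=|u_b|\big(e^{1-\kappa}-1\big)-|u_b|L\big(\theta,e^{1-\kappa}\big).
\]
Now $\Delta=\sigma V(0)(1-\kappa)$, and $|u_b|=\sigma V(0)\kappa-s_+$ by \eqref{gf}. Therefore
\[
|u_b|\big(e^{1-\kappa}-1\big)-\Delta=-\sigma V(0)\big(1-\kappa e^{1-\kappa}\big)-s_+\big(e^{1-\kappa}-1\big).
\]
If $s_+>0$, then $V(0)>v_*=v_b$ and $\kappa<1$. So the last term is nonpositive in all cases.
\end{proof}

\subsection{Proof of Proposition \ref{prop:entropy}}
On $[0,T]$ the volume is bounded above and below, with bounds that may at this point depend on $T$. Use a minimizer at time $t$, as a function of $z$, as a competitor at time $t'$. This gives
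\[
J(t')\le J(t)+C_T\big(d^2+dJ(t)^{1/2}\big),\qquad d=\|U(t')-U(t)\|.
\]
It follows that $J$ is bounded and continuous.

Fix $t<T$ and any minimizer $V$ at time $t$. Regard $V$ now as a function of $y\ge Y(t)$. For $\tau>0$, its restriction to $y\ge Y(t+\tau)$ is a reference at time $t+\tau$. Dropping the term $H^2$ on the interval that has left the domain, we get
\begin{align*}
J(t+\tau)-J(t)\le{}&\int_{Y(t+\tau)}^\infty\big[W(U(t+\tau),V)-W(U(t),V)\big]dy\\
&-\int_{Y(t)}^{Y(t+\tau)}\Big[\frac{Q(v(t)|V)}{p(V)}+\frac1\sigma L(q,f(V))\Big]dy+\Big[B(V(y))\Big]_{y=Y(t)}^{y=Y(t+\tau)} .
\end{align*}
Divide by $\tau$ and let $\tau\downarrow0$. By \eqref{Lag} and \eqref{h}, the difference quotient of $U$, extended by zero, converges in $L^2$ to $(u_y,-p(v)_y)(t)$. Since $\nabla_UW\in L^2$ and $\nabla_U^2W$ is bounded, the first line converges to $I$. The second line converges to $\mathcal P$, because $v$ and $q$ are continuous and $v_*<V<v_+$. No boundary trace of $h$ is needed. Lemmas \ref{lem:interior} and \ref{lem:boundary} yield
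\[
\limsup_{\tau\downarrow0}\frac{J(t+\tau)-J(t)}{\tau}\le-D_I-D_B\le0\qquad\text{for every }t<T .
\]
A continuous function with this property is nonincreasing. It is thus differentiable almost everywhere, and \eqref{diss} follows. \qed

\section{$H^1$-estimates}\label{sec:5}
We prove Proposition \ref{prop:H1}. In this section and the next, constants may depend on the data, but not on $T$. By Propositions \ref{prop:min} and \ref{prop:entropy}, at every time and for every minimizer,
\begin{equation}\label{basic}
\|H\|^2+\int Q(v|V)\,dz+\|q\|_{L^1\cap L^\infty}+\|f(V)\|_{L^1\cap L^\infty}\le C .
\end{equation}
Let $E(t):=\{z:v\notin K\}$. Lemma \ref{lem:rel}(1) gives
\begin{equation}\label{E}
\int_E(1+v)\,dz\le C .
\end{equation}
In particular, every point lies within distance $C$ of a point where $v\in K$. Since $\|(\sqrt\pi)_z\|^2\le CD_I$, it follows that for almost every $t$,
\begin{equation}\label{supp}
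\|p(v)\|_{L^\infty}+\|1/v\|_{L^\infty}\le C(1+\cD).
\end{equation}

\subsection{Estimate of $w$ in time average}
\begin{lemma}\label{lem:wavg}
If $0\le t\le T-1$, then $\int_t^{t+1}\|w\|^2\,dt'\le C$.
\end{lemma}
\begin{proof}
Outside $E$ we have $\pi\ge c$. So \eqref{uid} gives $\int_{E^c}w^2\le C(1+\cD)$.

To treat $E$, let $\phi$ be the convex $C^1$ function with $\phi=0$ on $K$ and $\phi''(v)=1/v$ outside $K$. Put $\mathcal I(t)=\int_{Y(t)}^\infty\phi(v)\,dy$; the integrand has compact support. Since $\dot Y>0$ and $u-u_b$ vanishes on the boundary,
\[
\mathcal I'\le\int\phi'(v)(u-u_b)_y\,dy=-\int_Ew\,(w+h-u_b)\,dz\le-\frac12\int_Ew^2\,dz+C .
\]
The last step uses \eqref{basic} and \eqref{E}. On the other hand, $\phi(v)\le C(1+v)|\phi'(v)|$ and $\|\phi'(v)\|_{L^\infty}\le\int_E|w|$. Hence \eqref{E} implies $\mathcal I^2\le C\int_Ew^2$, and so
\[
\mathcal I'+c\,\mathcal I^2+\frac14\int_Ew^2\,dz\le C .
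\]
This bounds $\mathcal I$ uniformly in time. Integration over $[t,t+1]$ completes the proof.
\end{proof}

\subsection{Pointwise bounds on the density}
\begin{lemma}\label{lem:v}
On $[0,T]$ we have $\|w\|+\|u-\hu(v)\|\le C$ and $C^{-1}\le v\le C$. Moreover,
\[
\int_t^{\min\{t+1,T\}}\|u_x\|^2dt'\le C .
\]
\end{lemma}
\begin{proof}
Fix $t_1\in[0,T]$. There is $t_0\in[0,t_1]$ with $t_1-t_0\le1$ and $\|w(t_0)\|\le C$. Indeed, take $t_0=0$ if $t_1\le1$, and use Lemma \ref{lem:wavg} otherwise. Let $V^0$ be a minimizer at time $t_0$, and put
\[
u^0(z):=\hu(V^0(z))+\sigma\big(V^0(0)-v_b\big)(1-z)_+ .
\]
Then $u^0(0)=u_b$, and $V^0_z$ and $u^0_z$ are bounded in $L^1\cap L^\infty$. Consider
\[
\mathcal F(t):=\int\Big(\frac12(u-u^0)^2+Q(v|V^0)\Big)dz .
\]
By \eqref{uid} and \eqref{basic}, $\mathcal F(t_0)\le C$.

In the variables $(t,z)$, the equations \eqref{Lag} become
\[
v_t=\dot Yv_z+u_z,\qquad u_t=\dot Yu_z-p(v)_z+(u_z/v)_z .
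\]
Integration by parts gives
\begin{align*}
\mathcal F'={}&-\dot Y\,Q(v|V^0)\big|_{z=0}+\dot Y\int\Big((u-u^0)u^0_z-(v-V^0)\,p(V^0)_z\Big)dz\\
&-\int\Big(\big(p(v)-p(V^0)\big)u^0_z+(u-u^0)\,p(V^0)_z\Big)dz-\int\frac{(u_z-u^0_z)u_z}{v}\,dz .
\end{align*}
We have $|v-V^0|\le C(1+Q(v|V^0))$, and \eqref{supp} also bounds $\dot Y$. Therefore
\[
\mathcal F'+\frac12\int\frac{u_z^2}{v}\,dz\le C(1+\cD)(1+\mathcal F).
\]
Since $\int_0^T\cD\le J(0)$, Gronwall's inequality yields
\begin{equation}\label{F}
\mathcal F(t_1)+\int_{t_0}^{t_1}\!\!\int\frac{u_z^2}{v}\,dz\,dt\le C .
\end{equation}

Let $V$ be a minimizer at time $t_1$. Lemma \ref{lem:rel}(2), \eqref{basic} and \eqref{F} give $\|V-V^0\|\le C$. Hence $\|u(t_1)-\hu(V)\|\le C$, and \eqref{uid} gives $\|w(t_1)\|\le C$. As $w=(\ln v)_z$ and every point is within distance $C$ of a point where $v\in K$, we get $|\ln v|\le C$. It follows that $\|v-V\|\le C$, and so $\|u-\hu(v)\|\le C$.

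Now that $\|w\|$ is bounded at all times, any $t_0$ may be used in \eqref{F}. The last claim follows, since $\int u_z^2v^{-1}dz=\int u_x^2\,dx$.
\end{proof}

\subsection{Estimate of $\|u_x\|$}
We return to the variable $x$. By Lemma \ref{lem:v}, $\|\rho_x\|\le C$. Interpolation applied to $u-\hu(v)$ gives $\|u\|_{L^\infty}^2\le C(1+\|u_x\|)$. Multiply
\[
u_t=\rho^{-1}u_{xx}-uu_x-\rho^{-1}(\rho^\gamma)_x
\]
by $-u_{xx}$ and integrate. Since the boundary value of $u$ is constant,
\[
\frac{d}{dt}\|u_x\|^2+c\|u_{xx}\|^2\le C\big(1+\|u_x\|^2\big)^2 .
\]
Thus $\frac{d}{dt}\ln(1+\|u_x\|^2)\le C(1+\|u_x\|^2)$, and the right-hand side has bounded integrals over unit time intervals. Each unit interval also contains a time at which $\|u_x\|\le C$. Hence $\|u_x\|\le C$ on $[0,T]$, and $\|u_{xx}\|^2$ has bounded integrals over unit intervals. The bounds on $u$, $u_t$ and $\rho_t$ follow from the equations. This proves Proposition \ref{prop:H1}. \qed

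\section{Long-time behavior}\label{sec:6}
We complete the proof of Theorem \ref{thm:main}. Set $A:=u-\hu(v)$. For any minimizer $V$, \eqref{uid} gives
\begin{equation}\label{A}
A=H+\big(q-f(V)\big)+\Big(\ln\frac vV\Big)_z+\sigma(v-V).
\end{equation}

\subsection{Convergence of the density}
\begin{lemma}\label{lem:convv}
As $t\to\infty$, we have $v(t,0)\to v_b$ and $\|f(v)A^2\|_{L^\infty}\to0$. Moreover,
\[
\sup_{x>0}|v(t,x)-\tv(x)|\to0\ \text{ if }s<0,\qquad \inf_{b\in\R}\sup_{x>0}|v(t,x)-\tv(x-b)|\to0\ \text{ if }s\ge0 .
\]
\end{lemma}
\begin{proof}
Since $\cD\in L^1(0,\infty)$, any sequence $t_n\to\infty$ can be changed by $o(1)$ so that \eqref{diss} holds at $t_n$ and $\cD(t_n)\to0$. By \eqref{UC} it suffices to consider such sequences. Choose a minimizer $V$ at each $t_n$, and suppress the index $n$.

The function $\pi$ is bounded above and below, and $\pi-1$ is bounded in $L^2$. So $D_I+D_B\to0$ implies
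\[
\|\pi_z\|\to0,\qquad \|v-V\|_{L^\infty}\to0,\qquad \int qH^2\,dz\to0,\qquad V(0)\to v_b .
\]
In particular $v(t_n,0)\to v_b$. Since $|N|\le C(H^2+|H|+|v-V|)$ and $\int q\le C$, \eqref{EL} gives
\begin{equation}\label{qf}
\|q-f(V)\|_{L^\infty}\le\gamma\sigma\int q|N|\,dz\to0 .
\end{equation}
By \eqref{A}, $\int qA^2\,dz\to0$. As $\|A\|\le C$ and $q-f(v)\to0$ uniformly, also $\int|f(v)|A^2\,dz\to0$. Uniform continuity then gives $\|f(v)A^2\|_{L^\infty}\to0$.

Now regard $V$ as a function of $x$. By \eqref{qf},
\[
V_x=\frac{qV}{v}=f(V)+o(1)\qquad\text{uniformly on }\R_+ .
\]
If $s<0$, continuous dependence for this ODE gives $V\to\tv$ locally uniformly. The convergence is uniform because $V$ is nondecreasing and $V\le v_+$.

If $s\ge0$, choose $b_n$ with $V(b_n)=\tv(0)$. Then $V(x)-\tv(x-b_n)\to0$ uniformly on each set $\{x\ge0:|x-b_n|\le R\}$. The convergence is uniform on $\R_+$ because $V$ is nondecreasing with values in $[v_-,v_+]$.
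\end{proof}

\subsection{Convergence of the velocity}
\begin{lemma}\label{lem:convu}
As $t\to\infty$, $\|A(t)\|_{L^\infty}\to0$.
\end{lemma}
\begin{proof}
Suppose that $|A(t_n,x_n)|\ge\e>0$ with $t_n\to\infty$. By \eqref{UC}, a subsequence of $(\rho,u)(t_n+\cdot,x_n+\cdot)$ converges locally uniformly to a continuous pair $(\rho^\infty,u^\infty)$ on $\R\times\Omega$. Here $\Omega$ is a closed half-line or the whole line. The limit solves the continuity equation in the interior. By \eqref{extra} and Lemma \ref{lem:convv}, it satisfies
\[
A^\infty(0,\cdot)\in L^2(\Omega),\qquad A^\infty(0,0)\ne0,\qquad f(v^\infty)A^\infty\equiv0 .
\]
The function $f$ has at most two zeros. Hence $v^\infty$ is locally constant in $(t,x)$ on the open set $\{A^\infty\neq0\}$, and the continuity equation gives $u^\infty_x=0$ there. So the continuous function $A^\infty(0,\cdot)$ is locally constant wherever it is nonzero. It is therefore a nonzero constant on $\Omega$, which contradicts $A^\infty(0,\cdot)\in L^2(\Omega)$.
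\end{proof}

Since $u=\hu(v)+A$ and $\tu=\hu(\tv)$, part (iii) of Theorem \ref{thm:main} is proved.

\subsection{Construction of shift}
Let $s\ge0$. The two lemmas provide a function $b(t)$ such that
\[
\sup_{x>0}\big|(\rho,u)(t,x)-(\tr,\tu)(x-b(t))\big|\to0 .
\]
Since $v(t,0)\to v_-$ and $\tv>v_-$ on $\R$, we must have $b(t)\to+\infty$. It remains to replace $b$ by a $C^1$ function.

Take a nonzero $\chi\in C_c^\infty(-1,1)$ with $\chi\ge0$, and set
\[
\Theta(t,Z):=\int\chi(x-Z)\rho(t,x)\,dx\quad(Z\ge1),\qquad \widetilde\Theta(Z):=\int_\R\chi(x-Z)\tr(x)\,dx .
\]
Then $\widetilde\Theta'<0$ on $\R$. The difference $\Theta(t,Z)-\widetilde\Theta(Z-b(t))$ and its $Z$-derivative tend to zero uniformly in $Z\ge1$. So for large $t$ the equation $\Theta(t,Z)=\widetilde\Theta(0)$ has exactly one root $Z(t)$. This root is simple, and $Z(t)-b(t)\to0$. By the implicit function theorem and the continuity equation, $Z$ is $C^1$ and
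\[
\dot Z(t)=\frac{\int\chi'(x-Z)\rho u\,dx}{\int\chi'(x-Z)\rho\,dx}\longrightarrow\frac{\int\chi'\tr\,\tu\,dx}{\int\chi'\tr\,dx}=s,
\]
because $\tr\,\tu=s\tr-\sigma$. Set $X(t)=Z(t)-st$ for large $t$, and extend it to a $C^1$ function on $[0,\infty)$. This proves parts (i) and (ii). \qed

\section{Estimates uniform in the viscosity}\label{sec:7}
We prove Theorem \ref{thm:inviscid}. In this section, constants depend only on $\gamma,\rho_+,u_+,u_b$. The change of variables $(t,x)\mapsto(t,x)/\mu$ reduces the problem to $\mu=1$ and divides $\cE_\mu$ by $\mu$. So let $\mu=1$ and $M:=1+\cE_1(0)$.

Testing \eqref{J} with $V\equiv v_+$ gives $J(0)\le CM$. Hence at every time a minimizer satisfies
\begin{equation}\label{M}
\int\big(H^2+Q(v|V)+q+f(V)\big)dz\le CM .
\end{equation}
If $s<0$, Lemma \ref{lem:f} gives $v_+-V\le Cf(V)$. Then Lemma \ref{lem:rel}(2) and \eqref{M} yield $\cE_1(t)\le CM$, as claimed.

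Let $s\ge0$, so that $v_b=v_-$ and $\hh(v_b)=u_b$. Fix $t$ and a minimizer $V$ at that time. Let $\ell$ be the length of $\{z:V<(v_b+v_+)/2\}$. Let $V^\sharp$ equal $v_b$ on $(0,\ell)$ and $v_+$ on $(\ell,\infty)$. By Lemma \ref{lem:f}, $|V-V^\sharp|\le Cf(V)$. Together with Lemma \ref{lem:rel}(1), this gives, for every bounded interval $\Omega\subset\R_+$,
\begin{equation}\label{step}
\int|V-V^\sharp|\,dz\le CM,\qquad \int_\Omega|v-V^\sharp|\,dz\le C\big(\sqrt{|\Omega|M}+M\big).
\end{equation}
We need to locate $\ell$.

\smallskip
\noindent$\bullet$ (Position of the boundary): The number $\kappa$ ranges over a compact subset of $(0,\infty)$. So \eqref{D} implies $|\kappa-1|+|\theta-1|\le C(D_B^{1/2}+D_B)$. Since $\dot Y=|u_b|\kappa\theta/v_b$, \eqref{diss} gives
\begin{equation}\label{Y}
\Big|Y(t)-\frac{|u_b|}{v_b}t\Big|\le C\big(\sqrt{tM}+M\big).
\end{equation}

\noindent$\bullet$ (Position of the shock): Let $\Lambda=k(t+M)$, where $k\ge1$ is so large that $Y(t)\le\Lambda/2$. The constants in this step do not depend on $k$. Let $\psi$ be smooth and nonincreasing, with $\psi=1$ on $(-\infty,1]$ and $\psi=0$ on $[2,\infty)$. For $0\le\tau\le t$, put
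\[
\chi(\tau,y):=\psi\Big(\frac{y-\sigma\tau}{\Lambda}\Big).
\]
Then $\chi=1$ for $0\le z\le\Lambda/2$, and $\chi=0$ for $z\ge C\Lambda$. By \eqref{Lag},
\[
\frac{d}{d\tau}\int_{Y(\tau)}^\infty\chi\,(v-v_+)\,dy=u_++v_+\dot Y-\int\chi_yA\,dy .
\]
Insert \eqref{A} in the last integral, and integrate its third term by parts. Lemma \ref{lem:rel}(1), \eqref{M} and $\Lambda\ge M\ge1$ give
\[
\Big|\int\chi_yA\,dy\Big|\le C\sqrt{M/\Lambda}.
\]
At $\tau=0$, Lemma \ref{lem:rel}(1) gives $|\int\chi(v-v_+)\,dy|\le C\sqrt{\Lambda M}$. Integrate in $\tau$, and use \eqref{step} and \eqref{Y}:
\[
(v_+-v_b)\int_0^\ell\chi\,dz=-u_+t-v_+Y(t)+O\big(\sqrt{\Lambda M}\big)=(v_+-v_b)\frac{st}{v_b}+O\big(\sqrt{\Lambda M}\big).
\]
In the last equality we used $u_+=s-\sigma v_+$ and $|u_b|=\sigma v_b-s$.

Since $t\le\Lambda/k$ and $\sqrt{\Lambda M}\le\Lambda/\sqrt k$, we can fix $k$ so that $\int_0^\ell\chi\,dz<\Lambda/2$. Then $\ell<\Lambda/2$, and this integral equals $\ell$. Thus
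\[
|v_b\ell-st|\le C\omega,\qquad \omega:=\sqrt{(t+M)M}.
\]

\noindent$\bullet$ (Conclusion): Let $z_*$ be the mass coordinate of the point $x=st$, so that $\int_0^{z_*}v\,dz=st$. By \eqref{step}, $\int_0^\ell v\,dz=v_b\ell+O(\omega)$. Hence $|\int_\ell^{z_*}v\,dz|\le C\omega$. Since $v\ge v_*/2$ outside a set of measure $CM$, we obtain $|z_*-\ell|\le C\omega$. Finally, by Lemma \ref{lem:rel}(2), \eqref{M} and \eqref{step},
\[
\cE_1(t)\le C\int\big(H^2+Q(v|V)+|V-V^\sharp|^2\big)dz+C|z_*-\ell|\le C\big(M+\sqrt{tM}\big).
\]
Scaling back gives \eqref{unif}. \qed

\end{document}
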